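\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\Span}{Span}

\newtheorem{teo}{Theorem}[section]
\newtheorem{Teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{ex}[teo]{Example}

\begin{document}

\title[Hilbert's tenth problem and Galois extensions with a law]
{Hilbert's tenth problem over Galois extensions of function fields
which satisfy a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

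\begin{abstract}
Let $K$ be a function field of characteristic $p$ with arbitrary constant
field. For every nontrivial group word $w$, we prove that $K$ is a
Diophantine subset of its maximal pro-$p$ extension whose Galois group
satisfies the law $w=1$. This covers the maximal pro-$p$ extensions of any
given nilpotency class, derived length, or exponent.

For all $m$, we prove the same for the maximal extension whose Galois group
has derived length at most $m$ and pro-$p$ commutator subgroup. If $K$ is a
global function field, it follows that Hilbert's tenth problem has a negative
answer over all these fields and over their rings of integral functions.

The definition of $K$ consists of chains of Artin--Schreier equations, whose
length is read from the Magnus expansion of $w$ modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

Hilbert's tenth problem over a ring $R$ asks for an algorithm which decides
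whether a system of polynomial equations has a solution in $R$. Over a global
function field there is no such algorithm, by the work of Pheidas, Videla,
Shlapentokh, and Eisentr\"ager (\cite{Phe91,Vid94,Shl96,Eis03}), while over
its algebraic closure the whole first-order theory is decidable. The problem
of classifying the fields in between goes back to J.~Robinson in the case of
$\mathbb{Q}$; for function fields it is posed in the introductions of
\cite{MSU24} and \cite{SS24}.

Shlapentokh and Springer proved in \cite{SS24} that the first-order theory of
an algebraic extension of $\F_p(t)$ is undecidable if its constant field is
infinite and it is \emph{$\ell$-bounded} for some prime $\ell\neq p$, a
condition which limits the powers of $\ell$ in the local degrees.
Mart\'inez-Ranero, Salcedo, and Utreras obtained first-order undecidability
for certain Kummer towers (\cite{MSU24,MU24}). These arguments use universal
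quantifiers, so they do not address Hilbert's tenth problem over the field.
In characteristic $0$, the rings of integers of abelian extensions of
$\mathbb{Q}$ have undecidable first-order theory by \cite{Spr26,MRS26}.

Here we define the base field itself, using only existential quantifiers.
A subset of $R$ is called \emph{Diophantine} if it is the projection on one
coordinate of the solution set of a finite system of polynomial equations
over $R$. For finite extensions, the closest result is due to Pasten and
Vidaux: if $q\equiv3\pmod4$, then $\F_q(t)$ is Diophantine in its finite
separable extensions with constant field $\F_q$ (\cite{PV26}). The extensions
we consider are infinite, in general nonabelian, and wildly ramified at
infinitely many places.

Throughout the paper, $K$ is a function field in one variable over an
arbitrary field $k$ of characteristic $p>0$. Every finitely generated
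transcendental extension of a field of characteristic $p$ has this form. We
fix a separable closure $K^\sep$ and set $\wp(z)\coloneqq z^p-z$.

\subsubsection*{Pro-$p$ extensions with a law.}

A \emph{word} is an element $w$ of a free group, and a group
\emph{satisfies} $w$ if all the values of $w$ in it are trivial. We denote by
$K_w$ the compositum of all the finite Galois extensions of $K$ whose group
is a $p$-group satisfying $w$.

\begin{Teo}[Thm. \ref{teo pro-p}]\label{A}
For every nontrivial word $w$, the field $K$ is Diophantine in $K_w$.
\end{Teo}

For example, $K_w$ can be the maximal pro-$p$ extension of nilpotency class
at most $c$, the maximal pro-$p$ extension of derived length at most $m$, or
the maximal Galois extension of exponent $p^e$.

\subsubsection*{Solvable extensions.}

Let $K_{[1]}\coloneqq K^\ab$ be the maximal abelian extension of $K$, and let
$K_{[m+1]}$ be the maximal abelian pro-$p$ extension of $K_{[m]}$. If $K$ is a
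global function field, the degree of $K_{[m]}/K$ at every place is divisible
by all positive integers, so these fields are not $\ell$-bounded for any
$\ell$.

\begin{Teo}[Thm. \ref{teo solvable}]\label{B}
For all $m\geq1$, the field $K$ is Diophantine in $K_{[m]}$.
\end{Teo}

\subsubsection*{Hilbert's tenth problem.}

By the previous theorems, the undecidability of $K$ is inherited by these
extensions.

\begin{Teo}[Thm. \ref{teo H10}, Cor. \ref{cor integers}]
Let $K$ be a global function field, and let $L$ be one of the fields of
Theorems \ref{A} and \ref{B}. Hilbert's tenth problem with coefficients in
$K$ has a negative answer over $L$, and the first-order theory of $L$ in the
language of rings is undecidable. Hilbert's tenth problem also has a negative
answer over the rings of integral functions of $L$.
\end{Teo}

We do not obtain a classification of all algebraic extensions. In particular,
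our method gives nothing for the trivial word, which corresponds to the full
maximal pro-$p$ extension. It also needs the commutator subgroup to be
pro-$p$, so it does not reach the maximal metabelian extension of $K$.

\subsubsection*{Chains of Artin--Schreier equations.}

Artin--Schreier equations have been used in this subject since \cite{Phe91},
where they define orbits of the Frobenius endomorphism. We use them in chains
\[
\wp(z_1)=f_1y^Q,\qquad \wp(z_2)=f_2z_1^Q,\qquad\dots,\qquad
\wp(z_n)=f_nz_{n-1}^Q,
\]
where $Q$ is a large power of $p$ and the $f_i$ are powers of a fixed element
$t\in K$.

If $y\in K$, the solutions generate an extension whose group embeds in the
group $\UT_{n+1}(\F_p)$ of unitriangular matrices. We take the largest $n$
for which this group satisfies $w$. If $y\notin K$, the Galois action on $y$
contributes one more row and column, and we show that the law $w$ then fails
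on one of finitely many fixed chains.

For this we must exclude that the equations split by accident. Over $K$, this
follows from an estimate of poles (Proposition \ref{prop independence}). We
also need a statement which holds uniformly over all abelian extensions of
$K$ of degree prime to $p$, whose genus is unbounded. We prove it by counting
the zeros of a Hankel determinant (Proposition \ref{prop tame}).

\section{Words and unipotent actions}

\subsection{Basic statements about the Magnus expansion}

The material of this subsection is classical. For the link between the Magnus
expansion and unitriangular representations, see \cite{Dwy75} and
\cite{Efr14}.

Let $\mu$ be the homomorphism from the free group on $x_1,\dots,x_r$ to the
units of the noncommutative power series ring
$\F_p\langle\!\langle X_1,\dots,X_r\rangle\!\rangle$ which sends $x_a$ to
$1+X_a$. It is injective. Indeed, take $w=x_{a_1}^{e_1}\cdots x_{a_s}^{e_s}$
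with $s\geq1$, $a_i\neq a_{i+1}$, and $e_i=p^{d_i}m_i$, where $p\nmid m_i$.
The coefficient of $X_{a_1}^{p^{d_1}}\cdots X_{a_s}^{p^{d_s}}$ in $\mu(w)$ is
$m_1\cdots m_s\neq0$.

\begin{Def}
Let $w$ be a nontrivial word. We denote by $\Phi_w$ the nonzero homogeneous
component of $\mu(w)-1$ of least degree, and we call its degree the
\emph{depth} of $w$.
\end{Def}

\begin{Def}
A linear action of a group $H$ on an $\F_p$-vector space $W$ is
\emph{unipotent of length $s$} if there are subspaces
$W=W_0\supseteq W_1\supseteq\dots\supseteq W_s=0$ such that
$(g-1)W_i\subseteq W_{i+1}$ for all $g\in H$ and all $i<s$.
\end{Def}

\begin{lemma}\label{lemma Magnus}
Let $w$ be a word of depth $d$, let $H$ act on $W$, and take
$g_1,\dots,g_r\in H$. If the action is unipotent of length $d+1$, the
following identity holds between endomorphisms of $W$:
\[w(g_1,\dots,g_r)-1=\Phi_w(g_1-1,\dots,g_r-1).\]
If it is unipotent of length $d$, both sides vanish. In particular,
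$\UT_d(\F_p)$ satisfies $w$.
\end{lemma}
\begin{proof}
If the length is $s$, any product of $s$ operators of the form $g-1$ is zero.
We can therefore substitute $g_a-1$ for $X_a$ in $\mu(w)$. The result is
$w(g_1,\dots,g_r)$, and the monomials of degree at least $s$ do not
contribute.
\end{proof}

\begin{Def}
The \emph{multilinear commutators} are the words obtained from the following
rules. Each variable is a multilinear commutator. If $u,u'$ are multilinear
commutators in disjoint sets of variables, so is
$[u,u']\coloneqq uu'u^{-1}u'^{-1}$.
\end{Def}

\begin{lemma}\label{lemma multilinear}
Let $w$ be a multilinear commutator in $d$ variables. Then $w$ has depth $d$,
every monomial of $\Phi_w$ contains each variable exactly once, and each
variable is the rightmost letter of some monomial of $\Phi_w$.
\end{lemma}
\begin{proof}
Up to terms of higher degree, $\mu([u,u'])-1$ is equal to
$\Phi_u\Phi_{u'}-\Phi_{u'}\Phi_u$. The monomials of the first product end
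with a variable of $u'$, and those of the second with a variable of $u$. There
is no cancellation between them, and the lemma follows by induction.
\end{proof}

\begin{ex}\label{ex words}
The groups of nilpotency class at most $c$ are defined by a multilinear
commutator of depth $c+1$. Those of derived length at most $m$ are defined by
a multilinear commutator of depth $2^m$. The word $x^{p^e}$ has depth $p^e$.
\end{ex}

\subsection{Application to Artin--Schreier equations}

For a field $F$ between $K$ and $K^\sep$, set
$\G_F\coloneqq\Gal(K^\sep/F)$. For $x\in F$ and $\sigma\in\G_F$ we write
\[\langle x,\sigma\rangle\coloneqq\sigma z-z\in\F_p,
\qquad\text{where }\wp(z)=x.\]
By Artin--Schreier theory, this pairing identifies $F/\wp(F)$ with the group
of continuous characters $\G_F\to\F_p$. If $F/K$ is finite of degree prime to
$p$, the map $K/\wp(K)\to F/\wp(F)$ is injective.

\begin{Def}
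Fix a power $Q$ of $p$ and elements $f_1,\dots,f_n\in K$. A \emph{chain of
type $(f_1,\dots,f_n)$} is a tuple $(z_0,\dots,z_n)\in(K^\sep)^{n+1}$ such
that
\[\wp(z_i)=f_iz_{i-1}^Q\quad\text{for }1\leq i\leq n.\]
We say that the chain \emph{starts at} $z_0$.
\end{Def}

The equations are additive, so the chains of a given type form an
$\F_p$-vector space with a linear action of $\G_K$.

\begin{lemma}\label{lemma chain}
Let $K\subseteq F\subseteq K^\sep$. The action of $\G_F$ on the space of the
chains of type $(f_1,\dots,f_n)$ which start at an element of $F$ is unipotent
of length $n+1$. If the chain $u$ starts at $y\in F$, for all
$\sigma_1,\dots,\sigma_n\in\G_F$ the last coordinate of
$(\sigma_n-1)\cdots(\sigma_1-1)u$ is
\[\langle f_1y^Q,\sigma_1\rangle\prod_{i=2}^n\langle f_i,\sigma_i\rangle.\]
\end{lemma}
\begin{proof}
Let $W_i$ be the subspace defined by $z_0=\dots=z_{i-1}=0$. On $W_0$ we have
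$z_0\in F$, and on $W_i$, for $1\leq i\leq n$, we have $z_i\in\F_p$. Hence
$(\sigma-1)W_i\subseteq W_{i+1}$ for all $\sigma\in\G_F$, and $W_{n+1}=0$.

The coordinate of index $1$ of $(\sigma_1-1)u$ is
$\langle f_1y^Q,\sigma_1\rangle$. If a chain in $W_i$, with $1\le i<n$, has
$z_i=c\in\F_p$, then $\wp(z_{i+1})=cf_{i+1}$. Its image under $\sigma-1$
therefore has $c\langle f_{i+1},\sigma\rangle$ as its coordinate of index
$i+1$, and the formula follows by induction.
\end{proof}

\section{Some estimates for Artin--Schreier classes}\label{section estimates}

In this section we assume that $k$ is algebraically closed, and we fix
$t\in K\setminus K^p$. Thus $K/k(t)$ is finite and separable, and $dt\neq0$.
The letter $v$ ranges over the normalized discrete valuations of $K/k$.

\subsection{Independence over the base field}

The first proposition says that a certain unipotent group has only the
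obvious rational points. Finiteness theorems of this kind for wound unipotent
groups go back to Oesterl\'e (\cite{Oes84}); we give a direct proof of the
statement we need.

\begin{prop}\label{prop independence}
There is a positive integer $j_0$ with the following property. If $J$ is a
finite set of integers which are prime to $p$ and at least $j_0$, then for all
large enough powers $Q$ of $p$ the additive map
\[K^J\to K/\wp(K),\qquad(b_j)_j\mapsto\sum_{j\in J}t^jb_j^Q\]
is injective.
\end{prop}
\begin{proof}
The $k$-span of the monomials $t^j$, with $j>0$ prime to $p$, injects into
$k(t)/\wp(k(t))$, because its nonzero elements have a pole of order prime to
$p$. The kernel of $k(t)/\wp(k(t))\to K/\wp(K)$ has at most $[K:k(t)]$
elements. Hence only finitely many polynomials in this span belong to
$\wp(K)$, and we take $j_0$ greater than their degrees.

Given $J$, set $V\coloneqq\Span_k\{t^j\}_{j\in J}$, so that
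$V\cap\wp(K)=0$. For all nonzero $h\in V$ we have $dh\neq0$, and the poles of
$h$ and $dh$ are bounded by a fixed divisor. The degrees of the divisors of
$h$ and $dh$ do not depend on $h$, so there is a constant $C$ such that
\[|v(h)|\leq C\quad\text{and}\quad|v(dh)|\leq C
\qquad\text{for all }v\text{ and all }h\in V\setminus\{0\}.\]

Take $Q>3C+2$, and suppose that $x\coloneqq\sum_jt^jb_j^Q$ is equal to
$\wp(z)$ with $z\in K$. Assume that at some place we have
$m\coloneqq-\min_jv(b_j)\geq1$. Let $\pi$ be a uniformizer at $v$, and write
$\pi^mb_j=\gamma_j+\pi r_j$ with $\gamma_j\in k$ and $v(r_j)\geq0$. The
element $h\coloneqq\sum_j\gamma_j^Qt^j\in V$ is nonzero, and
\[\pi^{Qm}dx=dh+\pi^Q\sum_jr_j^Q\,d(t^j).\]
The last summand has valuation at least $Q-C>C$, so $v(dx)\leq C-Qm$. On the
other hand $v(x)\geq-C-Qm$, which gives $v(z)\geq-(C+Qm)/p$. Since $dx=-dz$
and $v(dz)\geq v(z)-1$, we obtain
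\[Qm-C\leq\frac{C+Qm}{2}+1,\]
that is $Qm\leq3C+2$, a contradiction. Therefore all the $b_j$ are constant.
Then $x\in V\cap\wp(K)=0$, and all the $b_j$ vanish.
\end{proof}

\subsection{Annihilators and heights}

Fix a positive integer $s$, and let $R_d$ be the space of the forms of degree
$d$ in $K[X,Y]$. For a vector $z=(z_0,\dots,z_s)$ with entries in an extension
of $K$, we write $z^p\coloneqq(z_0^p,\dots,z_s^p)$. For a form $g$, we denote
by $g^{(p)}$ the form obtained by raising its coefficients to the $p$-th
power.

\begin{Def}
A nonzero form $g=\sum_lg_lX^lY^{d-l}\in R_d$, with $d\leq s$,
\emph{annihilates} $z$ if
\[\sum_{l=0}^dg_lz_{j+l}=0\quad\text{for }0\leq j\leq s-d.\]
Equivalently, the $K$-linear map on $R_s$ which sends $X^jY^{s-j}$ to $z_j$
vanishes on $gR_{s-d}$.
\end{Def}

The next lemma is a form of Sylvester's theorem on apolarity (see
\cite{IK99}).

\begin{lemma}\label{lemma Sylvester}
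Let $g$ be an annihilator of $z$ of least degree, and let $g'$ be another
annihilator. If $\deg g+\deg g'\leq s+1$, then $g$ divides $g'$.
\end{lemma}
\begin{proof}
Two coprime binary forms of degrees $a$ and $b$ generate all forms of degree
at least $a+b-1$. If $g''$ is the greatest common divisor of $g$ and $g'$, we
deduce that
\[gR_{s-\deg g}+g'R_{s-\deg g'}=g''R_{s-\deg g''}.\]
Hence $g''$ annihilates $z$, and by minimality it is proportional to $g$.
\end{proof}

\begin{oss}\label{oss Frobenius}
Suppose that $z$ is a nonzero multiple of a vector $a\in K^{s+1}$. It has an
annihilator of degree $d$ if and only if the $d+1$ columns of the Hankel
matrix $(a_{j+l})_{0\leq j\leq s-d,\,0\leq l\leq d}$ are linearly dependent.
This condition does not change if we replace $a$ with $a^p$. Hence $z$ and
$z^p$ have annihilators of the same degrees, and if $g$ has least degree for
$z$, then $g^{(p)}$ has least degree for $z^p$.
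\end{oss}

\begin{Def}
For a nonzero vector $a\in K^{s+1}$, we set $v(a)\coloneqq\min_jv(a_j)$ and
define its \emph{height} as $h(a)\coloneqq-\sum_vv(a)$. If $z$ is a nonzero
multiple of $a$ in an extension of $K$, we set $h(z)\coloneqq h(a)$.
\end{Def}

\begin{oss}\label{oss span}
The entries of $a$ lie in the Riemann--Roch space of a divisor of degree
$h(a)$. Therefore the $k$-span of the entries of $z$ has dimension at most
$h(z)+1$. Since $k$ is perfect, the same bound holds for the $k$-span of the
entries of $z^p$.
\end{oss}

\subsection{Abelian extensions of degree prime to \texorpdfstring{$p$}{p}}

In this subsection we set $q\coloneqq p^2$ and
$f_j\coloneqq(1+t)t^j$ for all $j\geq0$. We have $df_j\neq0$, so
$f_j\notin K^p$.

\begin{lemma}\label{lemma local}
For every $v$, the nonnegative number
\[C_v\coloneqq\sup\{v(1-b^qf_j^p-c^qf_j)\mid b,c\in K,\ j\geq0\}\]
is finite. There is a finite set $\Sigma$ of places, containing the poles of
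$t$, such that $C_v\leq p$ for all $v\notin\Sigma$.
\end{lemma}
\begin{proof}
Since $f_{j+q}=t^qf_j$, it suffices to consider $j<q$. The element $f_j$ has
degree $q$ over $K^q$, so $1,f_j,f_j^p$ are linearly independent over $K^q$.
They remain independent over the field $K_v^q$ of $q$-th powers of the
completion, because the first $q$ powers of a uniformizer are a basis both of
$K/K^q$ and of $K_v/K_v^q$. The subspace $f_j^pK_v^q+f_jK_v^q$ is closed and
does not contain $1$, hence $C_v$ is finite.

Choose $\Sigma$ so that for $v\notin\Sigma$ the function $t$ is regular at
$v$ and $v(df_j)=0$ for all $j<q$. At such a place $f_j=\gamma^q+\pi$, where
$\gamma\in k$ and $\pi$ is a uniformizer, and
\[1-b^qf_j^p-c^qf_j=(1-b\gamma^p-c\gamma)^q-b^q\pi^p-c^q\pi.\]
The nonzero terms on the right have distinct valuations modulo $q$. At least
one among $1-b\gamma^p-c\gamma$, $b$, and $c$ has nonpositive valuation, so
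the sum has valuation at most $p$.
\end{proof}

\begin{prop}\label{prop tame}
There is an integer $N_0$ with the following property. Let $E/K$ be a finite
abelian extension of degree prime to $p$, and let $x\in E^{p^2}$. If
$t^jx\in\wp(E)$ for all $0\leq j\leq N_0$, then $x=0$.
\end{prop}
\begin{proof}
Set $C\coloneqq\sum_{v\in\Sigma}C_v$, choose an integer
$s\geq\max\{19,4C+2\}$, and set $N_0\coloneqq s+1$. Write
$f\coloneqq(f_0,\dots,f_s)$. By assumption there is a vector $Z\in E^{s+1}$
such that $Z^p-Z=xf$. Suppose that $x\neq0$.

We have $E=\bigoplus_\chi E_\chi$, where $\chi$ ranges over the characters
$\Gal(E/K)\to k^\times$ and each eigenspace $E_\chi$ has dimension $1$ over
$K$. The $p$-th power map sends $E_\chi$ into $E_{\chi^p}$, and
$\chi\mapsto\chi^p$ is a permutation of the characters. Fix $\chi$ such that
$x$ has a nonzero component in $E_\chi$. For $i\in\Z$ set
$\chi_i\coloneqq\chi^{p^i}$, and call $x_i$ and $Z_i$ the components of $x$
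and $Z$ in $E_{\chi_i}$ and $E_{\chi_i}^{s+1}$. These sequences are periodic,
$x_0\neq0$, each $x_i$ is the $q$-th power of an element of $E_{\chi_{i-2}}$,
and
\begin{equation}\label{eq recursion}
Z_{i+1}=Z_i^p-x_{i+1}f\qquad\text{for all }i\in\Z.
\end{equation}

If $Z_{i+1}=0$, then $x_{i+1}f_0\in E^p$. Since $E/K$ is separable,
$f_0\notin E^p$, so $x_{i+1}=0$ and $Z_i=0$. By periodicity this would give
$x_0=0$. Hence every $Z_i$ is a nonzero multiple of a nonzero vector in
$K^{s+1}$.

\medskip\noindent\emph{Step 1: no $Z_i$ has an annihilator of degree at most
$9$.}
A form annihilates $f$ if and only if it is divisible by $X-tY$. Suppose that
$Z_{i+1}$ has an annihilator of degree at most $9$, and let $g_{i+1}$ be one
of least degree. By \eqref{eq recursion}, $(X-tY)g_{i+1}$ annihilates
$Z_i^p$. By Remark \ref{oss Frobenius} and Lemma \ref{lemma Sylvester}, which
applies because $s+1\geq20$, the vector $Z_i$ has an annihilator $g_i$ of
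least degree, and $g_i^{(p)}$ divides $(X-tY)g_{i+1}$.

We claim that $g_i^{(p)}$ divides $g_{i+1}$. This is clear if $X-tY$ does not
divide $g_i^{(p)}$. Otherwise $(X-tY)^p$ divides $g_i^{(p)}$, because the
latter has coefficients in $K^p$ and $t\notin K^p$. In that case $X-tY$
divides $g_{i+1}$, so $g_{i+1}$ annihilates $f$, and therefore $Z_i^p$. The
claim follows again from Lemma \ref{lemma Sylvester}.

In particular $\deg g_i\leq\deg g_{i+1}$, and we can repeat the argument. By
periodicity, the forms $g_i$ are defined for all $i$ and have the same degree.
They are unique up to scalars by Lemma \ref{lemma Sylvester}, and $g_{i+1}$ is
proportional to $g_i^{(p)}$. If we normalize one coefficient of $g_i$ to $1$,
all its coefficients are fixed by a power of Frobenius, so they lie in $k$.
Thus $g_{i+1}$ annihilates $Z_{i+1}$ and $Z_i^p$, but not $f$. By
\eqref{eq recursion}, $x_{i+1}=0$ for all $i$, a contradiction.

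\medskip\noindent\emph{Step 2: we have $h(Z_{i+2})\geq\frac32h(Z_i)-C$ for
all $i$.}
Applying \eqref{eq recursion} twice, we get
\[Z_{i+2}=Z_i^q-x_{i+1}^pf^p-x_{i+2}f.\]
Both $x_{i+1}^p$ and $x_{i+2}$ are $q$-th powers of elements of $E_{\chi_i}$.
If $\omega$ is a generator of $E_{\chi_i}$, we can therefore write
$Z_i=\omega a$ and $Z_{i+2}=\omega^qa'$, where
\[a'=a^q-b^qf^p-c^qf,\qquad a\in K^{s+1},\quad b,c\in K.\]
Set $\delta_v\coloneqq v(a')-qv(a)$. This number does not depend on $\omega$,
and
\[h(a')=qh(a)-\sum_v\delta_v.\]
Looking at an index $j$ with $v(a_j)=v(a)$, we see that $\delta_v\leq C_v$
for all $v$.

We now count the places $v\notin\Sigma$ such that $\delta_v>0$. By Step 1 the
Hankel matrix $(a_{j+l})_{0\leq j\leq s-9,\,0\leq l\leq9}$ has a nonzero minor
$\Delta$ of size $10$. The integers $v(\Delta)-10v(a)$ are nonnegative, do
not depend on $\omega$, and have sum $10h(a)$.

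Take $v\notin\Sigma$ with $\delta_v>0$, and choose $\omega$ so that $v(a)=0$.
The form $(X-tY)(X-t^pY)$ annihilates $f$ and $f^p$, so for $0\leq j\leq s-2$
we have
\[a_{j+2}^q-(t+t^p)a_{j+1}^q+t^{p+1}a_j^q
=a'_{j+2}-(t+t^p)a'_{j+1}+t^{p+1}a'_j.\]
The right hand side vanishes at $v$. Taking $q$-th roots in $k$, we find that
the reduction of $a$ at $v$ satisfies a monic linear recurrence of order $2$.
The Hankel matrix then has rank at most $2$ modulo $v$, and $v(\Delta)\geq8$.

There are thus at most $\frac{10}{8}h(a)$ such places, and at each of them
$\delta_v\leq p$ by Lemma \ref{lemma local}. We conclude that
\[h(a')\geq\Big(p^2-\frac54p\Big)h(a)-C\geq\frac32h(a)-C.\]

\medskip\noindent\emph{Step 3: conclusion.}
Applying Step 2 to an index at which $h(Z_i)$ is maximal, we get
$h(Z_i)\leq2C$ for all $i$. The $s+1$ entries of $x_0f=Z_{-1}^p-Z_0$ are
linearly independent over $k$. By Remark \ref{oss span} this forces
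$s+1\leq4C+2$, against the choice of $s$.
\end{proof}

\section{A Diophantine definition of the base field}

From now on the constant field $k$ is again arbitrary. We fix an integer
$n\geq1$ and a finite, possibly empty, set $S$ of places of $K/k$.

\subsection{Choice of the equations}

Let $K\bar k$ be the compositum of $K$ with an algebraic closure of $k$. It is
a function field over $\bar k$, so it is not perfect, and some $t\in K$ is not
a $p$-th power in $K\bar k$. Multiplying $t$ by a suitable $p$-th power, we
can assume that $v(t)>0$ for all $v\in S$.

We apply Section \ref{section estimates} to $K\bar k$ and $t$. Choose $2n$
distinct integers
\[J=\{j_1,j_2\}\cup\{e_2,\dots,e_n\}\cup\{e'_2,\dots,e'_n\},\]
all prime to $p$ and at least $j_0$. Choose also an integer
$N\geq\max\{N_0,j_1,j_2\}$ and a large enough power $Q\geq p^2$ of $p$. By
Propositions \ref{prop independence} and \ref{prop tame}, the latter applied
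to $F\bar k/K\bar k$, we have the following properties.
\begin{enumerate}
\item[(I)] The map $K^J\to K/\wp(K)$ which sends $(b_j)_j$ to
$\sum_jt^jb_j^Q$ is injective.
\item[(II)] If $F/K$ is a finite abelian extension of degree prime to $p$,
and $y\in F$ is such that $t^jy^Q\in\wp(F)$ for all $0\leq j\leq N$, then
$y=0$.
\end{enumerate}

\begin{Def}\label{def D}
For a field $L$ between $K$ and $K^\sep$, we denote by $D_n(L)$ the set of the
elements $y\in L$ such that, for all $0\leq j\leq N$, there are in $L^{n+1}$ a
chain of type $(t^j,t^{e_2},\dots,t^{e_n})$ and a chain of type
$(t^j,t^{e'_2},\dots,t^{e'_n})$, both starting at $y$.
\end{Def}

\begin{oss}
The set $D_n(L)$ is a Diophantine subset of $L$, defined by equations with
coefficients in $\F_p[t]$. It is an $\F_p$-vector space, and it is stable
under $\Gal(L/K)$ if $L/K$ is Galois. For $n=1$ the two types coincide, and
the condition reads $t^jy^Q\in\wp(L)$ for $0\le j\leq N$.
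\end{oss}

\begin{prop}\label{prop complete}
Suppose that $L$ contains every Galois extension of $K$ whose group embeds in
$\UT_{n+1}(\F_p)$ and in which the places of $S$ split completely. Then
$D_n(L)$ contains all $y\in K$ such that $v(y)>0$ for all $v\in S$.
\end{prop}
\begin{proof}
Fix one of the types in Definition \ref{def D}, and let $W$ be the space of
the chains of that type which start at an element of $\F_py$. It has dimension
at most $n+1$, and by Lemma \ref{lemma chain} the action of $\G_K$ on it is
unipotent. The coordinates of the elements of $W$ therefore generate a Galois
extension $E/K$ whose group embeds in $\UT_{n+1}(\F_p)$.

Take $v\in S$, and embed $E$ in a separable closure of $K_v$. We have
$v(y)>0$, $v(t)>0$, and $e_i,e_i'>0$. By induction and Hensel's lemma, the
right hand side of each equation of the chain lies in the maximal ideal of the
valuation ring of $K_v$, and all the solutions lie in that ring. Hence $v$
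splits completely in $E$, and $E\subseteq L$.
\end{proof}

\subsection{The action of the Galois group}

\begin{Def}\label{def admissible}
Let $w$ be a word. A finite group is \emph{$w$-admissible} if one of the
following holds:
\begin{enumerate}
\item[(a)] it is the direct product of a $p$-group satisfying $w$ and an
abelian group of order prime to $p$;
\item[(b)] it satisfies $w$, its commutator subgroup is a $p$-group, and $w$
is a multilinear commutator.
\end{enumerate}
A Galois extension is \emph{$w$-admissible} if the groups of all its finite
Galois subextensions are.
\end{Def}

In this subsection we fix a word $w$ of depth $n+1$ in $r$ variables, and a
finite $w$-admissible extension $E/K$. In both cases of the definition,
$\Gal(E/K)$ has a normal Sylow $p$-subgroup $P$, which satisfies $w$. Its
fixed field $F$ is an abelian extension of $K$ of degree prime to $p$.

For $2\leq i\leq n$, consider the characters of $\G_K$
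\[\psi_i\coloneqq\langle t^{e_i},\cdot\rangle,\qquad
\psi'_i\coloneqq\langle t^{e'_i},\cdot\rangle.\]
By (I) they are linearly independent, and so are their restrictions to $\G_F$.

\begin{lemma}\label{lemma wild}
Let $y\in D_n(E)$, and suppose that $\sigma y-y\in K$ for all
$\sigma\in\G_F$. Then $y\in F$.
\end{lemma}
\begin{proof}
The map $\beta:\G_F\to K$ which sends $\sigma$ to $\sigma y-y$ is a continuous
homomorphism with finite image. We must show that $\beta=0$.

Take $j\in\{j_1,j_2\}$, and let $u\in E^{n+1}$ be a chain of type
$(t^j,t^{e_2},\dots,t^{e_n})$ starting at $y$. Consider the space of all the
chains of this type which start at an element of $\F_py+K$. For
$\sigma\in\G_F$, the operator $\sigma-1$ sends it into the space of the chains
which start at an element of $K$. By Lemma \ref{lemma chain}, the action of
$\G_F$ on it is unipotent of length $n+2$. Write
\[\Phi_w=\sum_{\mathbf a}c_{\mathbf a}X_{a_n}\cdots X_{a_1}X_{a_0},
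\qquad\mathbf a=(a_0,\dots,a_n)\in\{1,\dots,r\}^{n+1}.\]
For all $g_1,\dots,g_r\in\G_F$, the element $w(g_1,\dots,g_r)$ fixes $u$,
because $P$ satisfies $w$. The chain $(g_{a_0}-1)u$ starts at
$\beta(g_{a_0})$, so Lemmas \ref{lemma Magnus} and \ref{lemma chain} give
\begin{equation}\label{eq law}
\sum_{\mathbf a}c_{\mathbf a}
\big\langle t^j\beta(g_{a_0})^Q,g_{a_1}\big\rangle
\prod_{i=2}^n\psi_i(g_{a_i})=0.
\end{equation}

Let $H\subseteq\G_F$ be the common kernel of $\psi_2,\dots,\psi_n$, with
$H=\G_F$ if $n=1$. Fix $\nu\in H\cap\ker\beta$, and define a character of
$\G_F$ by
\[\lambda(\sigma)\coloneqq\langle t^j\beta(\sigma)^Q,\nu\rangle.\]
Choose $\mathbf b=(b_0,\dots,b_n)$ with $c_{\mathbf b}\neq0$. If we replace
$g_{b_1}$ with $g_{b_1}\nu$ in \eqref{eq law}, the values of $\beta$ and of
the $\psi_i$ do not change. Subtracting the two identities, we get
\begin{equation}\label{eq difference}
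\sum_{\mathbf a\,:\,a_1=b_1}c_{\mathbf a}\,\lambda(g_{a_0})
\prod_{i=2}^n\psi_i(g_{a_i})=0\qquad\text{for all }g_1,\dots,g_r\in\G_F.
\end{equation}
If $\lambda,\psi_2,\dots,\psi_n$ were linearly independent on $\G_F$, we could
choose each $g_a$ so that $\lambda(g_a)=\delta_{a,b_0}$ and
$\psi_i(g_a)=\delta_{a,b_i}$ for all $i$. Then \eqref{eq difference} would
read $c_{\mathbf b}=0$. Hence $\lambda$ is a linear combination of the
$\psi_i$, and it vanishes on $H$.

Set $B\coloneqq\beta(H)$ and $d\coloneqq\dim_{\F_p}B$. We have shown that
$\langle t^jb^Q,\cdot\rangle$ vanishes on $H\cap\ker\beta$ for all $b\in B$
and $j\in\{j_1,j_2\}$. The same is then true for the characters attached to
all the elements
\[t^{j_1}b^Q+t^{j_2}b'^Q+\sum_{i=2}^n\gamma_it^{e_i},
\qquad b,b'\in B,\quad\gamma_i\in\F_p.\]
By (I), and because $[F:K]$ is prime to $p$, these are $p^{2d+n-1}$ distinct
characters of $\G_F$. But $H\cap\ker\beta$ has index $p^{d+n-1}$ in $\G_F$, so
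$d=0$.

Thus $\beta$ vanishes on $H$. For every $\F_p$-linear map
$\varepsilon:K\to\F_p$, the character $\varepsilon\circ\beta$ is therefore a
linear combination of the $\psi_i$. Using the chains of the second type, we
find in the same way that it is a linear combination of the $\psi'_i$. Hence
$\varepsilon\circ\beta=0$ for all $\varepsilon$, and $\beta=0$.
\end{proof}

\begin{lemma}\label{lemma tame}
We have $D_n(E)\cap F\subseteq K$.
\end{lemma}
\begin{proof}
Take $y\in D_n(E)\cap F$ and $0\leq j\leq N$. Let $u\in E^{n+1}$ be a chain of
type $(t^j,t^{e_2},\dots,t^{e_n})$ starting at $y$. The character
$\theta\coloneqq\langle t^jy^Q,\cdot\rangle$ of $\G_F$ factors through $P$.
We claim that
\begin{equation}\label{eq invariant}
\theta(\sigma^{-1}\tau\sigma)=\theta(\tau)
\qquad\text{for all }\sigma\in\G_K,\ \tau\in\G_F.
\end{equation}
In case (a) of Definition \ref{def admissible}, conjugation by $\sigma$
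induces an inner automorphism of $P$, and the claim is clear.

In case (b), we replace an innermost bracket of $w$ with a new variable. This
gives
\[w=w'([x,x'],x_2,\dots,x_n),\]
where $w'(x_1,\dots,x_n)$ is a multilinear commutator. By Lemma
\ref{lemma multilinear}, we can number $x_2,\dots,x_n$ so that
$X_n\cdots X_2X_1$ has a nonzero coefficient $c$ in $\Phi_{w'}$.

Let $g_1$ be the commutator of any two elements of $\G_K$. Then $g_1\in\G_F$,
and $\psi_i(g_1)=0$ for all $i$. Choose $g_2,\dots,g_n\in\G_F$ such that
$\psi_i(g_l)=\delta_{i,l}$. The element $w'(g_1,\dots,g_n)$ is a value of $w$,
so it fixes $u$. By Lemmas \ref{lemma Magnus} and \ref{lemma chain},
$\Phi_{w'}(g_1-1,\dots,g_n-1)u=0$, and the monomial $X_{a_n}\cdots X_{a_1}$
contributes to the last coordinate its coefficient times
\[\theta(g_{a_1})\prod_{i=2}^n\psi_i(g_{a_i}).\]
Only $X_n\cdots X_2X_1$ can contribute, so $c\,\theta(g_1)=0$. Hence $\theta$
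vanishes on all commutators, which implies \eqref{eq invariant}.

For all $x\in F$ we have
$\langle\sigma x,\tau\rangle=\langle x,\sigma^{-1}\tau\sigma\rangle$. By
\eqref{eq invariant}, we deduce that $t^j(\sigma y-y)^Q\in\wp(F)$ for all
$\sigma\in\G_K$ and all $0\leq j\leq N$. By (II), $\sigma y=y$.
\end{proof}

\subsection{Proof of the definability theorem}

\begin{teo}\label{main teo}
Let $w$ be a word of depth $n+1\geq2$, and let $L/K$ be a $w$-admissible
Galois extension. Then $D_n(L)\subseteq K$.

Suppose moreover that $L$ contains every Galois extension of $K$ whose group
embeds in $\UT_{n+1}(\F_p)$ and in which the places of $S$ split completely.
Then $K$ is Diophantine in $L$, with coefficients in $\F_p[t]$. If $S$ is
empty, $K=D_n(L)$.
\end{teo}
\begin{proof}
Each element of $D_n(L)$ lies in $D_n(E)$ for some finite Galois subextension
$E/K$. Suppose that
\[M\coloneqq D_n(E)/(D_n(E)\cap K)\]
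is nonzero. The finite $p$-group $P$ acts on the $\F_p$-vector space $M$, so
it fixes a nonzero vector. In other words, there is $y\in D_n(E)\setminus K$
such that $\sigma y-y\in K$ for all $\sigma\in\G_F$. By Lemma
\ref{lemma wild} we have $y\in F$, and by Lemma \ref{lemma tame} we have
$y\in K$, a contradiction. This proves the first statement.

Under the additional assumption, Proposition \ref{prop complete} gives
$K=D_n(L)$ if $S$ is empty. In general, by weak approximation, it shows that
every element of $K$ is a quotient of two elements of $D_n(L)$. Hence, for all
$x\in L$,
\[x\in K\iff\text{there are }y,y'\in D_n(L)\text{ and }z\in L
\text{ such that }xy'=y\text{ and }zy'=1.\qedhere\]
\end{proof}

\section{Applications}

\subsection{Application to maximal extensions}

\begin{teo}\label{teo pro-p}
For every nontrivial word $w$, the field $K$ is Diophantine in $K_w$. If $w$
has depth at least $2$, then $K$ is also Diophantine in the compositum of
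$K_w$ with any abelian extension of $K$ whose Galois group has order prime to
$p$.
\end{teo}
\begin{proof}
If $w$ has depth $1$, some variable has total exponent prime to $p$. Setting
the other variables to $1$, we see that no nontrivial $p$-group satisfies $w$,
so $K_w=K$.

Let $w$ have depth $n+1\geq2$. The extensions in the statement are
$w$-admissible by case (a) of Definition \ref{def admissible}. By Lemma
\ref{lemma Magnus}, they contain every Galois extension whose group embeds in
$\UT_{n+1}(\F_p)$. We conclude by Theorem \ref{main teo} with $S=\emptyset$.
\end{proof}

\begin{teo}\label{teo solvable}
For all $m\geq1$, the field $K$ is Diophantine in $K_{[m]}$.
\end{teo}
\begin{proof}
The extension $K_{[m]}/K$ is Galois. A finite Galois extension of $K$ lies in
it if and only if the commutator subgroup of its group is a $p$-group of
derived length at most $m-1$. Let $w$ be the multilinear commutator of depth
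$2^m$ from Example \ref{ex words}, and set $n\coloneqq2^m-1$. The extension is
$w$-admissible by case (b) of Definition \ref{def admissible}. By Lemma
\ref{lemma Magnus}, $\UT_{n+1}(\F_p)$ has derived length at most $m$, so
Theorem \ref{main teo} applies with $S=\emptyset$.
\end{proof}

\begin{oss}
If $L$ is the maximal pro-$p$ extension of $K$, then $\wp(L)=L$, and
$D_n(L)=L$ for all $n$. This is why the trivial word is excluded.
\end{oss}

\begin{oss}\label{oss split}
Both proofs work with an arbitrary finite set $S$. Thus $K$ is also
Diophantine in the maximal subextensions of $K_w$ and of $K_{[m]}$ in which
the places of $S$ split completely.

Similarly, let $K=\F_q(T)$ for a power $q$ of $p$, and let $L$ be generated by
all the torsion points of the Carlitz module. By Hayes' explicit class field
theory (\cite{Hay74}), $L/K$ is abelian and contains every abelian extension
in which $\infty$ splits completely. Theorem \ref{main teo} applies to it with
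$w=[x_1,x_2]$ and $S=\{\infty\}$.
\end{oss}

\subsection{Application to Hilbert's tenth problem}

We use two known results.

\begin{teo}[\cite{ES17}]\label{teo ES}
If $K$ does not contain an algebraic closure of $\F_p$, there is a finitely
generated subfield $K_0\subseteq K$ such that no algorithm decides whether a
system of polynomial equations with coefficients in $K_0$ has a solution in
$K$.
\end{teo}

For global function fields this is contained in
\cite{Phe91,Vid94,Shl96,Eis03}, and we can take $K_0=K$.

\begin{teo}[\cite{Rum80}]\label{teo Rumely}
Every global function field interprets $(\mathbb{N},+,\cdot)$, possibly with
parameters.
\end{teo}

\begin{teo}\label{teo H10}
Let $L$ be one of the fields of Theorem \ref{teo pro-p}, Theorem
\ref{teo solvable}, or Remark \ref{oss split}. If $K$ does not contain an
algebraic closure of $\F_p$, Hilbert's tenth problem over $L$, with
coefficients in a suitable finitely generated subfield of $K$, has a negative
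answer. If $K$ is a global function field, the first-order theory of $L$ in
the language of rings, without parameters, is undecidable.
\end{teo}
\begin{proof}
Given a system over $K_0$, we add for each unknown the equations which say
that it belongs to $K$. We obtain effectively a system over $K_0(t)$, which is
solvable in $L$ if and only if the first one is solvable in $K$. The first
statement follows from Theorem \ref{teo ES}.

If $K$ is a global function field, $L$ interprets $(\mathbb{N},+,\cdot)$ with
parameters by Theorem \ref{teo Rumely}. Robinson arithmetic is finitely
axiomatized, so the parameters for which the interpreting formulas give a
model of it form a nonempty set, definable without parameters. The sentences
which hold in all these models form a consistent extension of Robinson
arithmetic, which would be decidable if the theory of $L$ were. This is
impossible by \cite{TMR53}.
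\end{proof}

\begin{cor}\label{cor integers}
Let $K$ be a global function field, and let $L$ be as in Theorem
\ref{teo H10}. Let $A\subseteq K$ be the ring of the functions which are
regular outside a finite nonempty set of places, and let $\mathcal O$ be its
integral closure in $L$. Then $A$ is Diophantine in $\mathcal O$, and
Hilbert's tenth problem over $\mathcal O$, with coefficients in $A$, has a
negative answer.
\end{cor}
\begin{proof}
We first define the nonzero elements, as in \cite{DL78}. Fix two nonzero
nonunits $c_1,c_2\in A$ which generate the unit ideal. We claim that an
element $x\in\mathcal O$ is nonzero if and only if
\[xz=(c_1a_1-1)(c_2a_2-1)\quad\text{for some }a_1,a_2,z\in\mathcal O.\]
If $x=0$ there is no solution, because $\mathcal O\cap K=A$, so the $c_i$ are
not units in $\mathcal O$. If $x\neq0$, we work in the Dedekind domain
$\mathcal O\cap K(x)$. There we can write $(x)=I_1I_2$ with $I_i$ prime to
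$c_i$, and take as $a_i$ an inverse of $c_i$ modulo $I_i$.

Every element of $L$ is a quotient of two elements of $\mathcal O$. Clearing
denominators, we can therefore rewrite effectively any system over $L$ with
coefficients in $K$ as a system over $\mathcal O$ with coefficients in $A$.
Applied to the definition of $K$ in $L$, this defines $A=K\cap\mathcal O$ in
$\mathcal O$. The last statement follows from Theorem \ref{teo H10}.
\end{proof}

\end{document}
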